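# Semicontinuity of the spectrum for approximate singularities

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**(1.1)** The Hodge numbers attached to a polynomial map restrict the singularities of its fibres. By a theorem of Varchenko [V2], the spectra of the singular points of a hypersurface of degree $d$ are bounded, on every interval of length one, by the spectrum at infinity of a general polynomial of degree $d$. Steenbrink [St2] proved semicontinuity for arbitrary deformations of isolated singularities. Versions at infinity are due to García López and Némethi [GN] and to Némethi and Sabbah [NS]. All these results concern exact degenerations.

In this paper we show that no degeneration is needed. Varchenko's inequalities hold, with an arbitrarily small relative error, for a polynomial which only *resembles* given singularities in a number of disjoint regions. The regions may have unrelated sizes, and **the required accuracy does not depend on the degree** (see theorem (4.1) and corollaries (4.4), (4.5)). This uniformity allows us to let the degree go to infinity, and in section 5 we obtain Varchenko's bound for the nodes of entire functions.

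The main tool is a Schwarz lemma for flat sections of a variation of Hodge structure, theorem (3.1). Its constants depend neither on the rank nor on the number of singular points of the variation. Examples are given in section 6.

**(1.2)** Fix $n\ge1$. The spectrum of an isolated singularity $g:(\mathbb C^{n+1},0)\to(\mathbb C,0)$ consists of $\mu(g)$ rational numbers in $(-1,n)$. The multiplicity of $\alpha$ is the dimension of $Gr_F^p$ of the generalized $e(-\alpha)$-eigenspace of the vanishing cohomology, where $n-p-1<\alpha\le n-p$ and $e(x)=\exp(2\pi ix)$. We write $s_I(g)$ for the number of spectral numbers in an interval $I$. The node $q=x_1^2+\dots+x_{n+1}^2$ has the single spectral number $(n-1)/2$.

The spectrum at infinity of a polynomial of degree $d$ with non-singular highest degree form consists of the numbers
$$\frac{k_1+\dots+k_{n+1}}d-1,\qquad 0<k_i<d .$$
Let $s_I(d)$ be the number of them which lie in $I$. Varchenko's bound for the number of nodes is Arnold's number
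$$A_n(d)=\#\Big\{k\in\mathbb Z^{n+1}\ \Big|\ 0<k_i<d,\quad \tfrac{(n-1)d}2+1<\sum k_i\le\tfrac{(n+1)d}2\Big\}.$$
Set $A_n=\lim_{d\to\infty}A_n(d)/d^{n+1}$. Then $A_1=1/2$, $A_2=23/48$ and $A_n\sim\sqrt{6/(\pi n)}$.

**(1.3)** *Definition:* A *model* is a polynomial $g$ with an isolated singularity at $0\in g^{-1}(0)$, together with a closed Milnor ball $B$. An *$\varepsilon$-singularity of type $g$* of a polynomial $f$ is an injective complex affine map $\varphi:B\to\mathbb C^{n+1}$ such that, for some $\lambda\in\mathbb C^*$,
$$|\lambda\,f\circ\varphi-g|<\varepsilon\quad\text{on }B .$$
If $g=q$ and $B$ is the unit ball, we allow $\varphi$ to be any holomorphic embedding of a neighbourhood of $B$, and we speak of an *$\varepsilon$-node*. Two $\varepsilon$-singularities are *disjoint* if their images are disjoint.

**(1.4)** Arguments based on Tristram–Levine signatures ([BN], [BNR]) do not need exact singular points, but they see the spectrum only modulo 2. For $n=1$ this loses nothing. For large $n$ the resulting bound for nodes is about $d^{n+1}/2$, instead of $A_nd^{n+1}$. Neither can one reduce to the exact case by solving for a nearby singular polynomial. The number of conditions can be far larger than the number of coefficients (see (6.2)).

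Theorem (3.1) may be regarded as a local form of the theorem of the fixed part [Sch], and its proof starts from the same curvature computation. The distance decreasing property of period maps [GS] and the estimates for approximate Hodge classes in [CDK] are related results. They depend on the position of the punctures or on the variation. The use of the suspension $f+z^d$ is Varchenko's idea.

Cohomology groups have complex coefficients. A Hodge structure will mean a complex space $V=\bigoplus V^p$ with a hermitian form $Q$, such that the sum is orthogonal and $(-1)^pQ$ is positive definite on $V^p$. We write $v=\sum v^p$ and $\|v\|^2=\sum(-1)^pQ(v^p,v^p)$.

The space $\mathrm{End}\,V$ is again a Hodge structure. Its form is $\mathrm{tr}(SS'^\dagger)$, where $\dagger$ denotes the $Q$-adjoint, and its norm is the Hilbert–Schmidt norm. If $S$ has degree $k$, then $S^\dagger=(-1)^kS^*$, where $*$ is the adjoint for $\|\cdot\|$.

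## 2. The cyclic covering and its vanishing cohomology

**(2.1)** To a polynomial $f$ of degree $\le d$ we attach its homogenization of degree $d$, which defines a hypersurface $X\subset\mathbb P^{n+1}$. Let $Y\subset\mathbb P^{n+2}$ be the cyclic covering given by $f+z^d=0$.

Fix $a\in\frac1d\mathbb Z\setminus\mathbb Z$ and put $I=(a,a+1)$. Write
$$a=n-p-j/d,\qquad p\in\mathbb Z,\quad 0<j<d .$$
If $X$ is smooth, let $V\subset H^{n+1}(Y)$ be the subspace on which the pull-back by $z\mapsto e(1/d)z$ acts as $e(j/d)$. It consists of primitive classes. Hence it is a Hodge structure, with $V^k=V\cap H^{k,n+1-k}$ and with $Q$ a constant multiple of $\int u\wedge\bar v$.

By Griffiths' description of the cohomology of a hypersurface ([Gr], cf. [GN, §4]), $\dim V^p$ is the number of solutions of
$$k_0+k_1+\dots+k_{n+1}+j=(n+2-p)d,\qquad 0<k_i<d .$$
Eliminating $k_0$ we get
$$\dim V^p=s_I(d).$$

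**(2.2)** Consider now a family $f_s=f_0+sh$ of polynomials of degree $\le d$, with the following properties:

- $X_0$ has exactly one singular point $P$, this point is affine, and $h(P)\ne0$;
- up to a unit and a change of coordinates, the germ of $f_0$ at $P$ is $g$;
- no spectral number of $g$ is congruent to $a$ modulo $\mathbb Z$.

Near $(P,0)$ the total space of the family $Y_s$ is smooth. After multiplying $z$ by a unit, the function $s$ on it becomes $-f_0/h+z^d$. The germs $-f_0/h$ and $g$ have the same spectrum, since the spectrum is constant in $\mu$-constant families [V1].

Let $M\subset Y_s$ be the Milnor fibre at $(P,0)$, and let $L\subset H^{n+1}(M)$ be the eigenspace corresponding to $V$. By the Sebastiani–Thom theorem of [SS], which is compatible with the action on $z$ (cf. [GN, (4.14)]), $L$ carries the spectral numbers $\alpha+j/d$, where $\alpha$ runs over the spectrum of $g$. Therefore
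$$\dim L=\mu(g),\qquad \dim Gr^p_FL=s_I(g),$$
and the eigenvalues of the monodromy $T$ on $L$ are the numbers $e(a-\alpha)\neq1$.

We also have the exact sequence of mixed Hodge structures [St1]
$$H^{n+1}(Y_0)\longrightarrow H^{n+1}(Y_s)\longrightarrow H^{n+1}(M),$$
where the middle term carries the limit structure. It shows that each eigenvalue of $T$ on $V$ is $1$ or one of the $e(a-\alpha)$.

Let $W\subset V$ be the part of $V$ coming from $H_c^{n+1}(M)$. The composition of the variation map with the natural map $H^{n+1}_c(M)\to H^{n+1}(M)$ is $T-1$. Hence the natural map is bijective on our eigenspace, and $W\to L$ is an isomorphism. The kernel of $V\to L$ is $W^\perp$, so $V=W\oplus W^\perp$.

Let $E$ be the projector onto $W$ along $W^\perp$. It commutes with $T$, and
$$E^\dagger=E,\qquad \mathrm{tr}(EE^\dagger)=\mu(g).$$
Moreover, $E$ preserves the limit Hodge filtration $F_{\lim}$. Indeed, in the real mixed Hodge structure $V+\bar V$, the kernel of the restriction to $M$ and its orthogonal space are complementary substructures. It follows also that the trace of $E$ on $Gr^p_{F_{\lim}}V$ is $s_I(g)$.

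Consider the non-integral numbers among the $\alpha-a$ and the $\alpha-\alpha'$, with $\alpha,\alpha'$ in the spectrum of $g$. Let $\beta>0$ be such that all of them have distance at least $2\beta$ from $\mathbb Z$.

**(2.3) Lemma:** *Let $E^0$ be the component of degree $0$ of $E$ for the Hodge structure of $Y_s$. As $s\to0$,*
$$\|E-E^0\|^2=O(|s|^\beta),\qquad \mathrm{tr}(E^0\,|\,V^p)\longrightarrow s_I(g).$$

*Proof:* Write $s=e(\zeta)$ with $0\le\mathrm{Re}\,\zeta\le1$, and $T=T_{ss}\exp N$ with $T_{ss}^m=1$. The operator $T_{ss}$ preserves $F_{\lim}$. Choose a $T_{ss}$-stable complement $\mathfrak q$ of $F^0_{\lim}\mathrm{End}\,V$. By the nilpotent orbit theorem [Sch], the Hodge filtration of $Y_s$ is
$$F_s=\exp(\zeta N)\exp(\Gamma)\,F_{\lim},\qquad \Gamma=\sum_{k>0}\Gamma_k\,s^{k/m},\quad\Gamma_k\in\mathfrak q ,$$
and $T_{ss}\Gamma_kT_{ss}^{-1}=e(k/m)\Gamma_k$. If $\Gamma_k\ne0$, then $e(k/m)$ is a quotient of two eigenvalues of $T$. Hence $k/m\ge2\beta$, and $\Gamma=O(|s|^{2\beta})$.

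The conjugate $E'$ of $E$ by $\exp(\zeta N)\exp(\Gamma)$ preserves $F_s$, and its trace on $Gr^p_{F_s}V$ is $s_I(g)$. Now $E$ commutes with $N$. Also, the Hodge norm agrees with a flat norm up to powers of $|\log|s||$ [Sch, (6.6)]. Therefore $\|E-E'\|=O(|s|^\beta)$.

This gives the second assertion, and it bounds the components of $E$ of negative degree. Those of positive degree have the same norms, because $E^\dagger=E$. ∎

The implied constant in (2.3) depends on the family. The purpose of the next section is to remove this dependence.

## 3. A Schwarz lemma for flat sections

Let $D_r$ be the open disc of centre $0$ and radius $r$, and put $D=D_1$.

**(3.1) Theorem:** *Given an integer $\ell\ge1$ and $\beta>0$, there are $r_0>0$ and $C>0$ with the following property.*

*Let $\Sigma\subset D$ be a closed discrete set containing $0$. Let $V=\bigoplus_{|p|\le\ell}V^p$ be a polarized complex variation of Hodge structure on $D\setminus\Sigma$. Let $v$ be a single-valued flat section with $Q(v,v)=1$, such that $\|v-v^0\|^2=O(|t|^\beta)$ as $t\to0$. Then*
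$$\|v-v^0\|^2\le C\,|t|^{\beta/2^\ell}\qquad\text{on } D_{r_0}\setminus\Sigma .$$

We stress that $r_0$ and $C$ do not depend on $V$, on $\Sigma$, or on the constant implied in the hypothesis.

Put
$$a_p=\|v^p\|^2,\qquad b_p=a_p-a_{p-1}+a_{p-2}-\cdots,\qquad u=\|v\|^2=\sum a_p .$$
Thus $a_p=b_p+b_{p-1}$, $\ |b_p|\le u$, and $b_\ell=(-1)^\ell$. From $Q(v,v)=1$ we also get
$$1\le u\le1+2\|v-v^0\|^2 .$$

**(3.2) Lemma:**

*a) If $b_{p-1}<k$ on an open set, where $k$ is a constant, then $\log(b_p+k)$ is subharmonic on that set.*

*b) There is $\gamma>0$, depending only on $\ell$, such that $u^{-\gamma}$ is superharmonic.*

*Proof:* Write $\partial=\partial/\partial t$ and $\Delta=\partial\bar\partial$. The flat connection decomposes as
$$\nabla_{\partial}=D'+\theta,\qquad \nabla_{\bar\partial}=D''+\theta^* .$$
Here $D'+D''$ is a metric connection preserving each $V^p$, the operator $\theta$ has degree $-1$, and $[D'',\theta]=0$. Since $v$ is flat,
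$$D'v^p=-\theta v^{p+1},\qquad D''v^p=-\theta^*v^{p-1}.$$
Hence $\partial a_p=-\langle\theta v^{p+1},v^p\rangle-\langle\theta v^p,v^{p-1}\rangle$. Taking alternating sums and differentiating once more, we find
$$\partial b_p=-\langle\theta v^{p+1},v^p\rangle,\qquad \Delta b_p=\|\theta v^{p+1}\|^2+\|\theta^*v^p\|^2 .$$
The number $|\partial b_p|^2$ is at most $a_p\|\theta v^{p+1}\|^2$, and also at most $a_{p+1}\|\theta^*v^p\|^2$. Therefore
$$|\partial b_p|^2\le H_p\,\Delta b_p,\qquad H_p:=\frac{a_pa_{p+1}}{a_p+a_{p+1}},$$
where $H_p=0$ if $a_p=a_{p+1}=0$.

Under the hypothesis of a) we have $b_p+k>a_p\ge H_p$. So $(b_p+k)\Delta b_p\ge|\partial b_p|^2$, which proves a).

For b), note that $u=b_\ell+2\sum b_p$, the sum being over $-\ell\le p<\ell$. By the Cauchy–Schwarz inequality,
$$|\partial u|^2\le\Big(2\sum H_p\Big)\Delta u .$$
We have $2H_p\le(a_p+a_{p+1})/2$, with equality only if $a_p=a_{p+1}$. Thus
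$$2\sum H_p\le u-\frac{a_{-\ell}+a_\ell}2,$$
with equality only if all the $a_p$ are equal. In particular $2\sum H_p<u$ for every non-zero vector $(a_p)$ with non-negative entries. By homogeneity and compactness, $2\sum H_p\le u/(1+\gamma)$ for some $\gamma=\gamma(\ell)>0$. Then
$$\Delta u^{-\gamma}=-\gamma\,u^{-\gamma-2}\big(u\Delta u-(1+\gamma)|\partial u|^2\big)\le0 .\qquad∎$$

**(3.3) Lemma:** *If $u\le2$ on $D_r\setminus\Sigma$, then on this set*
$$\|v-v^0\|^2\le4\ell\cdot16^\ell\,|t/r|^{\beta/2^\ell}.$$

*Proof:* After rescaling we may assume $r=1$. Let $p<0$, $K\ge1$ and $0<\sigma\le\beta$. We claim that
$$b_{p-1}\le K|t|^\sigma\quad\Longrightarrow\quad b_p\le16K\,|t|^{\sigma/2}.$$

Define radii $R_i$ by $R_i^\sigma=4^{-i}$, and let $x_i$ be the supremum of $b_p$ on $D_{R_i}\setminus\Sigma$. Since $p<0$, we have $|b_p|\le\|v-v^0\|^2$. So $0\le x_i\le2$ and $x_i=O(4^{-i})$.

Let $i\ge1$ and $k_i=4^{1-i}K$. By (3.2.a), $\log(b_p+k_i)$ is subharmonic on $D_{R_{i-1}}\setminus\Sigma$. It is bounded above, so it extends subharmonically across $\Sigma$. Hadamard's three circles theorem gives
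$$(x_i+k_i)^2\le(x_{i-1}+k_i)(x_{i+1}+k_i).$$

Put $y_i=2^{-i}-\frac12\,4^{-i}$. The sequence $x_i/y_i$ is non-negative and tends to $0$, so it attains a maximum $m$. If this happens at $i=0$, then $m\le4$. If it happens at some $i\ge1$ and $m>0$, then
$$(my_i+k_i)^2\le(my_{i-1}+k_i)(my_{i+1}+k_i),$$
that is,
$$m\,(y_i^2-y_{i-1}y_{i+1})\le k_i\,(y_{i-1}-2y_i+y_{i+1}).$$
The bracket on the left equals $8^{-i}/4$, and the bracket on the right is at most $2^{-i}/2$. So $m\le8K$ in all cases. For $R_{i+1}\le|t|<R_i$ we obtain
$$b_p\le8K\,2^{-i}\le16K|t|^{\sigma/2},$$
which proves the claim.

Start from $b_{-\ell-1}=0\le|t|^\beta$ and apply the claim $\ell$ times. We get
$$a_p=b_p+b_{p-1}\le2\cdot16^\ell|t|^{\beta/2^\ell}\qquad(p<0).$$
For $p>0$ apply the same argument to the complex conjugate variation, whose component of degree $p$ is $\overline{V^{-p}}$. ∎

*Proof of theorem (3.1):* Let $r\le1$ be the largest radius such that $u\le2$ on $D_r\setminus\Sigma$. It is positive, because $u\to1$ as $t\to0$. By (3.3), it is enough to bound $r$ from below in terms of $\ell$ and $\beta$.

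Again by (3.3), there is $\kappa=\kappa(\ell,\beta)<1/2$ such that $u\le3/2$ on $D_{2\kappa r}\setminus\Sigma$. The function $u^{-\gamma}$ is positive and superharmonic, so it extends across $\Sigma$. The minimum principle on the annulus $\kappa r<|t|<1$ gives
$$u^{-\gamma}\ge\Big(\frac32\Big)^{-\gamma}\,\frac{\log|t|}{\log(\kappa r)} .$$

There is $r_0=r_0(\gamma,\kappa)\le1/2$ such that
$$\frac{\log(2r)}{\log(\kappa r)}\ge\Big(\frac34\Big)^\gamma\qquad\text{whenever } r<r_0 .$$
If $r<r_0$, we would therefore have $u\le2$ on $D_{2r}\setminus\Sigma$, against the choice of $r$. Hence $r\ge r_0$. ∎

## 4. The semicontinuity theorem

The main result of the paper is the following.

**(4.1) Theorem:** *Fix finitely many models in $n+1$ variables, with Milnor numbers at most $\mu_0$, and fix $\eta>0$. There is $\varepsilon>0$, depending only on these data, with the following property.*

*Let $d\ge\mu_0+2$. Let $f$ be any polynomial of degree $\le d$ which has pairwise disjoint $\varepsilon$-singularities of types $g_1,\dots,g_k$, taken from the given models. Let $a\in\frac1d\mathbb Z\setminus\mathbb Z$, and assume that every spectral number of the models has distance at least $\eta$ from $a+\mathbb Z$. Then, for $I=(a,a+1)$,*
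$$\sum_{i=1}^k s_I(g_i)\le(1+\eta)\,s_I(d).$$

**(4.2)** *Remarks:*

a) There is no hypothesis on the behaviour of $f$ at infinity, on its other critical points, or on $k$.

b) The theorem does not lower Varchenko's bound for true singular points. I do not know whether the factor $1+\eta$ can be omitted.

The proof uses the following piece of linear algebra.

**(4.3) Lemma:** *Let $V$ be a Hodge structure and let $0<\delta\le1/2$. Let $U_1,\dots,U_k$ be pairwise $Q$-orthogonal subspaces, such that $\|u-u^p\|\le\delta\|u\|$ for every $u$ in any $U_i$. Then*
$$(1-2\delta^2)\sum\dim U_i\le\dim V^p .$$

*Proof:* Put $Q'=(-1)^pQ$. On each $U_i$ we have
$$Q'(u,u)\ge(1-2\delta^2)\|u\|^2\ge\tfrac12\|u\|^2 .$$
Hence the sum $U$ of the $U_i$ is direct, and $Q'$ is positive definite on it.

Consider the semi-positive form $\|u-u^p\|^2$ on $U$, and its trace with respect to $Q'$. Using $Q'$-orthonormal bases of the $U_i$, we see that the trace is at most $2\delta^2\dim U$.

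On the kernel of the projection $U\to V^p$ this form equals $\|u\|^2$, which is at least $Q'(u,u)$. So the trace is at least the dimension of the kernel, hence at least $\dim U-\dim V^p$. ∎

*Proof of theorem (4.1):* The inequalities in (1.3) are strict, so we may perturb $f$. We assume from now on that:

- $f$ has degree $d$ and non-singular highest degree form;
- its critical points are non-degenerate, with distinct non-zero critical values;
- it does not vanish at the centre $\varphi(0)$ of any of the given $\varepsilon$-singularities.

Then $X$ is smooth. Let $V$ and $p$ be as in (2.1), so that $\dim V^p=s_I(d)$.

In the first three steps we work with one $\varepsilon$-singularity $\varphi:B\to\mathbb C^{n+1}$, of type $g$ and Milnor number $\mu$. Put $G=\lambda f\circ\varphi$, and let $B'$ be the ball concentric with $B$ of half the radius. By Cauchy's estimates there is $\delta_0>0$, depending only on the models, with the following property. If a holomorphic function is $\delta_0$-close to $g$ on $B$, then its zero set is smooth along $\partial B'$ and transversal to it.

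**Step 1: a disc of polynomials.** We look for a function $h$ on $B$ such that:

- $h\circ\varphi^{-1}$ is a polynomial of degree $\le d$;
- $|h|\le C_1\varepsilon$ on $B$, where $C_1$ depends only on the models;
- the projective hypersurface of $f_0:=f-\lambda^{-1}h\circ\varphi^{-1}$ has a single singular point $P$;
- $P$ lies in the interior of $\varphi(B')$, it has type $g$, and $h(\varphi^{-1}P)\ne0$.

For an $\varepsilon$-node, $G$ has a critical point at distance $O(\varepsilon)$ from the origin. We take for $h$ the constant given by its critical value.

In the other cases $\varphi$ is affine. Take $h=h'+h''$. Here $h'$ is the Taylor polynomial of degree $\mu+1$ of $G-g$ at $0$, and $h''$ is a small general polynomial of degree $\le d$ vanishing to order at least $\mu+2$ at $0$. The bound for $h$ follows from Cauchy's estimates, and $h(0)=G(0)\ne0$. The germ $G-h$ is right equivalent to $g$, since $g$ is $(\mu+1)$-determined. As $d\ge\mu+2$, the polynomials $h''$ have no common zero in $\mathbb P^{n+1}$ other than the origin. By Bertini's theorem there is no further singular point.

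Put $s_1=2C_1\varepsilon/\delta_0$ and
$$f_s=f_0+\frac s{s_1}\,\lambda^{-1}h\circ\varphi^{-1},\qquad s\in D .$$
Then $f_{s_1}=f$, and the family satisfies the hypotheses of (2.2). If $\varepsilon$ is small, then $s_1<1$, and $G_s:=\lambda f_s\circ\varphi$ is $\delta_0$-close to $g$ for all $s\in D$.

The set $\Sigma$ of those $s\in D$ for which $X_s$ is singular is finite, because $s_1\notin\Sigma$. We have no other information about it. The spaces $V_s$ of (2.1) form a polarized variation of Hodge structure on $D\setminus\Sigma$.

**Step 2: the projector is single-valued.** For $s\notin\Sigma$ let $Z_s\subset Y_s$ be the part lying over $\varphi(B')$. It is the $d$-fold cyclic covering of $B'$ branched along $\{G_s=0\}$. By the choice of $\delta_0$, the $Z_s$ form a locally trivial family. Hence the classes in $V_s$ which are Poincaré dual to cycles of $Z_s$ form a local subsystem $W_s\subset V_s$ on $D\setminus\Sigma$.

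Join $G_s$ to $g-t$, where $t\neq0$ is small, inside the complex line through these two functions. We can do this through functions which are $\delta_0$-close to $g$ and have smooth zero set in $B'$, since the singular members form a discrete set. It follows that $Z_s$ is equivariantly homotopy equivalent to the Milnor fibre of $g+z^d$. So $\dim W_s\le\mu$.

For $s$ near $0$, the space $W_s$ contains the $\mu$-dimensional space $W$ of (2.2), so the two are equal. Thus $Q$ is non-degenerate on $W_s$ for all $s$. The $Q$-orthogonal projector $E$ onto $W_s$ is therefore a single-valued flat section of $\mathrm{End}\,V_s$ on the whole of $D\setminus\Sigma$.

**Step 3: application of the Schwarz lemma.** Let $m$ be a common denominator of the spectral numbers of the models. Then (2.3) holds with $\beta=\frac12\min(\eta,1/m)$.

Choose $\delta\le1/4$ with $(1-8\delta^2)^{-1}\le1+\eta$. Apply (3.1) to $v=E/\sqrt\mu$, with $\ell=n+1$. We obtain $r_1>0$, depending only on $\eta$ and the models, such that
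$$\|E-E^0\|\le\delta\qquad\text{on }D_{r_1}\setminus\Sigma .$$
We take $\varepsilon$ so small that $s_1<r_1$.

The operator $E^0$ preserves each $V^k_s$ and is self-adjoint for the Hodge norm. The component of degree $0$ of the identity $E^2=E$ gives
$$\|(E^0)^2-E^0\|\le\|(E-E^0)^2\|\le\delta^2 .$$
So every eigenvalue of $E^0$ is within $2\delta^2$ of $0$ or of $1$.

Let $S_s\subset V_s^p$ be the sum of the eigenspaces for the eigenvalues close to $1$. Its dimension is constant on the connected set $D_{r_1}\setminus\Sigma$. As $s\to0$ the eigenvalues tend to $0$ and $1$, by the first assertion of (2.3). The second assertion then shows that $\dim S_s=s_I(g)$.

Now put $s=s_1$ and $U=E(S_{s_1})\subset W_{s_1}$. For $x\in S_{s_1}$ and $u=Ex$ we have
$$\|u\|\ge(1-2\delta^2-\delta)\|x\|\ge\tfrac12\|x\|,\qquad \|u-u^p\|\le\|(E-E^0)x\|\le2\delta\|u\| .$$
In particular, $\dim U=s_I(g)$.

**Step 4: conclusion.** Each $\varepsilon$-singularity has its own disc, but all the discs pass through $f$. So we obtain subspaces $U_1,\dots,U_k$ of the same Hodge structure $V$, with $\dim U_i=s_I(g_i)$. They are represented by cycles lying over disjoint subsets of $\mathbb C^{n+1}$, hence they are pairwise $Q$-orthogonal. Lemma (4.3), with $2\delta$ in place of $\delta$, gives
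$$(1-8\delta^2)\sum s_I(g_i)\le\dim V^p=s_I(d).\qquad∎$$

The restriction on the interval disappears if we allow an additive error.

**(4.4) Corollary:** *Given finitely many models and $\eta>0$, there are $\varepsilon>0$ and $d_0$ with the following property. Let $d\ge d_0$, and let a polynomial of degree $\le d$ have pairwise disjoint $\varepsilon$-singularities of types $g_1,\dots,g_k$. Then for every $a\in\mathbb R$ and $I=(a,a+1]$,*
$$\sum s_I(g_i)\le s_I(d)+\eta\,d^{\,n+1}.$$

*Proof:* Let $m$ be a common denominator of the spectral numbers of the models, and let $\nu$ be the integer with $\nu/m\le a<(\nu+1)/m$. Take $\eta'<1/(4m)$ and $d>1/\eta'$. Then there is $a'\in\frac1d\mathbb Z$ with
$$\frac\nu m+\eta'\le a'\le\frac{\nu+1}m-\eta',\qquad|a'-a|\le2\eta' .$$
For $I'=(a',a'+1)$ we have $s_{I'}(g_i)=s_I(g_i)$. The sum $k_1+\dots+k_{n+1}$ takes each value at most $d^n$ times, so
$$s_{I'}(d)\le s_I(d)+3\eta'd^{n+1}.$$
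Now apply (4.1) to $I'$, with $\eta'\le\eta/4$ in place of $\eta$. ∎

**(4.5) Corollary:** *For all $n$ and $\eta>0$ there is $\varepsilon>0$ such that, for every $d\ge3$, a polynomial of degree $\le d$ has at most $(1+\eta)A_n(d)$ pairwise disjoint $\varepsilon$-nodes.*

*Proof:* Take $0<\eta'\le1/8$ and put
$$K=\lfloor(n+1)d/2\rfloor+1+\lfloor\eta'd\rfloor,\qquad I=(K/d-2,\ K/d-1).$$
Then $\eta'/2\le K/d-(n+1)/2<1/2$. So $I$ contains $(n-1)/2$, and (4.1) applies with $\eta'/2$ in place of $\eta$. Moreover,
$$s_I(d)\le A_n(d)+\eta'd^{n+1}.$$
The quotient $A_n(d)/d^{n+1}$ is positive and has a positive limit, so it is bounded below. The result follows by taking $\eta'$ small. ∎

**(4.6)** *Remark:* Corollary (4.5) says that critical values cannot cluster. Suppose that the critical points $P_i$ of $f$ have disjoint Morse charts, with $f\circ\varphi_i=f(P_i)+\rho_iq$ on the unit ball. Apply (4.5) to $f-c$. It shows that no point $c\in\mathbb C$ lies in more than $(1+\eta)A_n(d)$ of the discs $|t-f(P_i)|<\varepsilon|\rho_i|$.

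## 5. Nodes of entire functions

The nodes of an entire function are only approximate nodes of its Taylor polynomials, and the degrees of these polynomials tend to infinity. Corollary (4.5) is adapted to this situation.

**(5.1) Theorem:** *Let $\rho>0$, and let $G$ be an entire function on $\mathbb C^{n+1}$ with $|G(x)|\le C\exp|x|^\rho$. Let $\mathcal N$ be a set of nodes of the hypersurface $G=0$ such that*
$$|\det\mathrm{Hess}\,G(P)|\ge\exp\big((n+1)|P|^\rho-o(|P|^\rho)\big)\qquad(P\in\mathcal N,\ |P|\to\infty).$$
*Then*
$$\limsup_{r\to\infty}\ \frac{\#\{P\in\mathcal N:\ |P|\le r\}}{(\rho\,r^\rho)^{n+1}}\le A_n .$$

*Proof:* Fix $\eta,\delta>0$, and let $\varepsilon\le1$ be given by (4.5). For large $r$ put
$$R=(1+\delta)(r+1),\qquad d=\lceil\rho R^\rho\rceil .$$
Write $G=\sum G_k$ with $G_k$ homogeneous of degree $k$, and let $f=\sum_{k\le d}G_k$.

Cauchy's estimates give $|G_k(x)|\le C(|x|/R)^k\exp R^\rho$. For $k\ge d$, the function $y^k\exp(-y^\rho)$ is increasing on $[0,R]$. So for $|x|\le r+1$,
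$$|G_k(x)|\exp(-|x|^\rho)\le C(1+\delta)^{-k}\exp\big(R^\rho(1-(1+\delta)^{-\rho})\big).$$
Summing over $k>d$ we obtain, for $|x|\le r+1$,
$$|G(x)-f(x)|\le C'\exp(|x|^\rho-cR^\rho),$$
where $c=\rho\log(1+\delta)-1+(1+\delta)^{-\rho}>0$.

Let $P\in\mathcal N$ with $|P|\le r$, and consider
$$G_P(\xi)=\exp(-|P|^\rho)\,G(P+r^{-\rho}\xi).$$
On the unit ball this function is bounded independently of $P$ and $r$. Its Hessian at $0$ is therefore bounded, and by hypothesis its determinant has modulus at least $\exp(-o(r^\rho))$. So there is $\sigma=\exp(-o(r^\rho))\le1$, independent of $P$, which bounds all the singular values of this Hessian from below.

Choose a linear map $\Lambda$ of norm $\le2\sigma^{-1/2}$ which transforms the quadratic part of $G_P$ into $q$. Put $\tau=c'\varepsilon\sigma^{3/2}$, where $c'$ is a small constant. Taylor's formula gives
$$|\tau^{-2}G_P(\tau\Lambda x)-q(x)|<\varepsilon/2\qquad(|x|\le1).$$
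Replacing $G$ by $f$ changes the left hand side by $O(\tau^{-2}\exp(-cR^\rho))$, which tends to $0$. Hence $x\mapsto P+r^{-\rho}\tau\Lambda x$ is an $\varepsilon$-node of $f$ when $r$ is large.

In the coordinate $\xi$ the image of this map has radius at most $2c'\sigma$. The other critical points of $G_P$ are at distance at least a fixed multiple of $\sigma$ from the origin. So these $\varepsilon$-nodes are pairwise disjoint if $c'$ is small.

By (4.5) their number is at most $(1+\eta)A_n(d)$. Since $d/(\rho r^\rho)\to(1+\delta)^\rho$, the theorem follows by letting $\eta$ and $\delta$ tend to $0$. ∎

## 6. Examples

**(6.1)** *Case $n=2$.* By (4.5), a surface of large degree $d$ has at most $(23/48+\eta)d^3$ disjoint $\varepsilon$-nodes.

The singularity $x_1^2+x_2^2+x_3^3$ has spectrum $\{1/3,2/3\}$. For $I=(-1/3,2/3]$ we have $s_I(d)/d^3\to31/54$. By (4.4) there are at most $(31/108+\eta)d^3$ disjoint $\varepsilon$-singularities of this type.

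For true singular points of surfaces, Miyaoka's inequality [Mi] gives the better constants $4/9$ and $1/4$.

**(6.2)** *Chmutov's hypersurfaces.* Let $T_d$ be the Chebyshev polynomial. A suitable fibre of $\sum T_d(x_i)$ has asymptotically
$$2^{-n-1}\binom{n+1}{\lfloor(n+1)/2\rfloor}\,d^{\,n+1}$$
nodes (see [AGV]). After a small general perturbation they become $\varepsilon$-nodes whose critical values are all different. As $n\to\infty$, the ratio of their number to $A_nd^{n+1}$ tends to $1/\sqrt3$. So (4.5) has the right order of magnitude in both $d$ and $n$.

A polynomial of degree $d$ has only about $d^{n+1}/(n+1)!$ coefficients. For $n\ge2$ this is less than the number of these $\varepsilon$-nodes.

**(6.3)** *Degeneration to a double hypersurface.* Let $\{H=0\}$ be a smooth hypersurface of degree $d/2$, and let $G$ have degree $\le d$. At a node of the divisor $\{G=0\}$ on $\{H=0\}$ there are local coordinates $y_0=H,y_1,\dots,y_n$ in which
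$$G=y_1^2+\dots+y_n^2+y_0\,b(y).$$
For a small fixed $\delta$, substitute $y_0=\sqrt\tau\,\delta x_0$ and $y_i=\delta x_i$. Then
$$\frac{H^2+\tau G}{\tau\delta^2}=x_0^2+\dots+x_n^2+O(\sqrt\tau).$$
So each such node gives an $\varepsilon$-node of $H^2+\tau G$ for small $\tau$. Here the charts are not affine, and the limiting hypersurface is non-reduced.

**(6.4)** *Entire functions.* Some lower bound for the Hessian is necessary in (5.1). Cornalba and Shiffman [CS] constructed entire functions $G_1,G_2$ on $\mathbb C^2$, of order zero, whose number of transversal common zeros in a ball grows as fast as one wishes. All these points are nodes of $G_1G_2=0$.
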